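\documentclass[12pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\dv}{\mathrm{div}\,}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title{On the energy identity and uniqueness for the stationary Navier--Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-36pt}

\begin{abstract}
Let $\Omega$ be a bounded Lipschitz domain in $\R^n$. For $n\le4$ every $W_0^{1,2}(\Omega)$ solution of the stationary Navier--Stokes system with right-hand side $f\in W^{-1,2}(\Omega)$ satisfies the energy identity, and the solution is unique if $f$ is small. We prove that both statements are false in every dimension $n\ge5$. There are arbitrarily small $f$ for which, besides an approximation solution, the system has a solution violating the energy inequality. In dimension $3$ the same happens for power-law fluids with exponent $6/5<p<9/5$, and the bound $9/5$ is sharp.
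\end{abstract}

\section{Introduction}

Throughout the paper $\Omega\subset\R^n$ is a bounded domain with Lipschitz boundary. Our subject is the Dirichlet problem
\begin{equation}\label{NS}
-\Delta u+\dv(u\otimes u)+\nabla q=f,\quad \dv u=0,\quad u\in W_0^{1,2}(\Omega),
\end{equation}
with $f\in W^{-1,2}(\Omega)$. This is a convection-diffusion system whose solenoidal drift is the unknown itself. Write $\mathcal V$ for the set of solenoidal fields in $C_0^\infty(\Omega)$ and $V_p$ for its closure in $W_0^{1,p}(\Omega)$. A field $u\in V_2$ is called a solution of \eqref{NS} if
$$
\int_\Omega(\nabla u-u\otimes u):\nabla\varphi\,dx=(f,\varphi)\quad\text{for all}\quad\varphi\in\mathcal V.
$$
The formal substitution $\varphi=u$ gives the energy identity
\begin{equation}\label{EI}
\int_\Omega|\nabla u|^2\,dx=(f,u).
\end{equation}
For $n\le4$ this substitution is legitimate, and the solution is unique for small $f$, see \cite{Temam,Galdi}. The proofs rest on the embedding $W_0^{1,2}\subset L^4$, which fails for $n\ge5$. To our knowledge, it has remained open whether the two statements themselves survive. We show that they do not.

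The same question arises in the physical dimension for power-law fluids:
\begin{equation}\label{PL}
-\dv(|Du|^{p-2}Du)+\dv(u\otimes u)+\nabla q=f,\quad \dv u=0,\quad u\in W_0^{1,p}(\Omega).
\end{equation}
Here $Du$ is the symmetric gradient, $f\in W^{-1,p'}(\Omega)$ and $p'=p/(p-1)$. Solutions are sought in $V_p\cap L^2(\Omega)$ and are defined by the analogous integral identity. The energy identity is known for $p\ge3n/(n+2)$. We show that this exponent is sharp in every odd dimension $n\ge3$.

\section{Approximation solutions}

For the scalar equation $-\dv(\nabla u+au)=f$ with a solenoidal drift $a$, Zhikov \cite{Zh04} distinguished the solutions obtained by approximation, which satisfy the energy inequality. He also constructed a solution for which this inequality is reversed. Further examples of nonuniqueness are due to Cie\'slak and O\.za\'nski \cite{CO}. On the positive side, uniqueness and the energy identity hold if $a\in L^2(\Omega)$ \cite{Zh97}. Surnachev \cite{Sur} proved them for $a=\dv A$, where $A$ is skew-symmetric and $\exp(\gamma|A|)\in L^1(\Omega)$ for some $\gamma>0$.

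We adapt the notation of \cite{Sur} to the nonlinear problem. Put
$$
[u,\varphi]=-\int_\Omega u\otimes u:\nabla\varphi\,dx,\quad\varphi\in\mathcal V,
$$
and let $D_p$ be the set of $u\in V_p\cap L^2(\Omega)$ for which $[u,\cdot]$ is bounded in the norm of $V_p$. For such $u$ the functional $[u,\cdot]$ extends to $V_p$. The set $D_p$ consists exactly of the solutions of \eqref{PL} with all possible right-hand sides, and $D_2$ plays the same role for \eqref{NS}. Every solution satisfies, respectively,
\begin{equation}\label{BR}
\int_\Omega|Du|^p\,dx+[u,u]=(f,u)\quad\text{or}\quad\int_\Omega|\nabla u|^2\,dx+[u,u]=(f,u).
\end{equation}
So the energy identity means $[u,u]=0$. It holds if $u\in L^{2p'}(\Omega)$, and by the Sobolev theorem this is automatic when $p\ge3n/(n+2)$.

Problem \eqref{NS} has a solution for every $n$ and $f$, obtained by the Galerkin method \cite{Temam}. Problem \eqref{PL} has a solution for every $p>2n/(n+2)$ and every $f$, obtained by regularization and Lipschitz truncation \cite{FMS,DMS}. In both cases the solution is a weak limit of fields for which the dissipation does not exceed the work of $f$. By lower semicontinuity it satisfies the energy inequality $[u,u]\ge0$. As in \cite{Zh04}, we speak of approximation solutions.

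Finally, $tu\in D_p$ for $u\in D_p$ and $t\in\R$, and
\begin{equation}\label{HOM}
[tu,tu]=t^3[u,u].
\end{equation}
Thus everything depends on whether $[u,u]$ vanishes identically on $D_p$.

\section{Around the Bernoulli function}

Convex integration has produced nontrivial stationary solutions of the unforced Navier--Stokes system, first for $n\ge4$ in the work of Luo \cite{Luo}; see \cite{CH,Zhao} for recent developments. These constructions work in classes below $W^{1,2}$. For the evolution problem, Cheskidov and Luo \cite{CL} found solutions with finite dissipation which violate the energy balance, with a force in $L^{2-\varepsilon}_tH^{-1}_x$. Nonuniqueness for evolutionary power-law flows was studied in \cite{BMS}.

The stationary problem has a rigidity of its own. If $u$ and $q$ are smooth and $\dv u=0$, then
\begin{equation}\label{BER}
\dv(Bu)=G\cdot u,\quad\text{where}\quad B=\tfrac12|u|^2+q,\quad G=\dv(u\otimes u)+\nabla q.
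\end{equation}
In the absence of forces, therefore, energy cannot pass from one streamline to another. The Bernoulli function $B$ is also the main tool in the construction of regular solutions in higher dimensions \cite{FR,Str}.

Here is the informal idea of our example. Let two adjacent parallel streams have speeds $U$ and $(1+\delta)U$. The work done by a shear stress between them is only a fraction $\delta$ of the power that it transmits. So we let a thin jet carry energy as a small relative excess $\delta$ of $B$, and we confine the jet by a swirl. The outer half of the jet hands its excess to the inner half and is then peeled off. The inner half is accelerated, and the process is repeated. If the numbers $\delta_j$ are summable, a positive flux of energy reaches the tip of the jet.

Two ingredients are borrowed. The equations of slender swirling flow and their flow force invariant are classical, see Benjamin \cite{Ben}. The cancellation of a stress by the mean momentum flux of fast oscillations comes from convex integration \cite{DLS}. It is also applied to a slender vortex in OpenAI's construction of forced blow-up, see the exposition \cite{LR}. No theorem from these works is used below.

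\section{Main result}

\begin{theorem}\label{T1}
Let $n\ge5$ and $\varepsilon>0$. There is $f$ with $\|f\|_{W^{-1,2}(\Omega)}<\varepsilon$ for which \eqref{NS} has at least two solutions. One of them has compact support and satisfies
$$
\int_\Omega|\nabla u|^2\,dx>(f,u).
$$
For another right-hand side of norm less than $\varepsilon$ there is a solution satisfying the opposite strict inequality.
\end{theorem}

This is a consequence of the following statement, which does not involve the viscous term.

\begin{theorem}\label{T2}
Let $n\ge3$, let $k$ be the largest odd number not exceeding $n$, and let
$$
\frac65<p<\frac{3k}{k+2}.
$$
Then there is a compactly supported $u\in D_p$ with $[u,u]\ne0$.
\end{theorem}

To deduce Theorem~\ref{T1}, note that $p=2$ is admissible when $n\ge5$. The field $tu$ solves \eqref{NS} with a right-hand side whose norm is $O(|t|)$ as $t\to0$. By \eqref{HOM}, the sign of $[tu,tu]$ is at our disposal. If it is negative, then $tu$ violates the energy inequality by \eqref{BR}, and an approximation solution with the same right-hand side is a second solution.

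For $n=5$ both $u$ and $f$ are smooth outside a single point. The force is singular at that point, and we claim nothing about $f=0$ or about smooth $f$. For \eqref{PL} we leave open the case $n=2$ and, for even $n\ge4$, the range $3(n-1)/(n+1)\le p<3n/(n+2)$.

\section{Slender vortices}

Until the last step of the proof we assume that $n=m+1$, where $m\ge2$ is even, and that
\begin{equation}\label{RANGE}
\frac{3(n-1)}{n+2}<p<\frac{3n}{n+2}.
\end{equation}
In particular $1<p<m$. Points of $\R^n$ are written as $(x,z)$ with $x\in\R^m=\mathbb C^{m/2}$. Put
$$
r=|x|,\quad e_r=x/r,\quad e_\theta=ix/r,\quad y=r^m/m .
$$
Then $\partial_r=r^{m-1}\partial_y$, and $dx=|S^{m-1}|\,dy$ for radial functions.

A \emph{profile} is a triple of smooth functions $\psi,V,P$ of $(y,s)$ with the following properties. For small $y$, the function $\psi$ is proportional to $y$ and $V=0$. For large $y$, all three functions vanish. The supports of $V$ and $\nabla_{y,s}\psi$ are disjoint, and
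\begin{equation}\label{CYC}
P_y=V^2/(my).
\end{equation}
Given $\kappa>0$, set $s=\kappa z$ and
\begin{equation}\label{VEL}
v=\psi_ye_z+\kappa\hat v\,e_r+Ve_\theta,\quad \hat v=-r^{1-m}\psi_s .
\end{equation}
This field is smooth and solenoidal. The swirl $Ve_\theta$ has acceleration $-r^{-1}V^2e_r$, which is balanced by \eqref{CYC}. Hence
\begin{equation}\label{RES}
\dv(v\otimes v)+\nabla P=\kappa g\,e_z+\kappa^2(\hat v\hat v_r+\psi_y\hat v_s)e_r,
\end{equation}
where
\begin{equation}\label{G}
g=\psi_y\psi_{ys}-\psi_s\psi_{yy}+P_s=\partial_s(\psi_y^2+P)-\partial_y(\psi_s\psi_y).
\end{equation}
We call $g$ the residual of the profile.

Let $\delta>0$ be small, $\eta=\delta^{2p}$, and $\lambda\in[\sqrt2,2]$. In one step below $\eta$ will vary with $s$, by a bounded factor and with $|\eta'|\le C\eta$. The constants $c,C$, and those implied by $O(\cdot)$ and $\asymp$, do not depend on $\delta,\lambda,\kappa$. The letter $\Lambda$ stands for any quantity of the form $C\eta^{-C}$.

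Fix three smooth functions:
\begin{itemize}
\item $b\ge0$, compactly supported in $(0,1)$, with $\int b=1$;
\item $\theta$, nondecreasing, with $\theta=0$ on $(-\infty,1]$ and $\theta=1$ on $[2,\infty)$;
\item $h$, with $h(t)=t$ for $t\le-1$ and $h(t)=0$ for $t\ge0$.
\end{itemize}
Put $h_\eta(t)=1+\eta h((t-1)/\eta)$, a smoothing of $\min(t,1)$. Let $\tilde h_\eta(t)$ be equal to $h_\eta(t)$ for $t\ge1/2$ and to $1-h_\eta(1-t)$ for $t\le1/2$.

\medskip
\textbf{Jets.} Let $Q\in\{1,1/2\}$. Let $\cW(\xi,s)\asymp1$ be a function with bounded derivatives, equal to some $W(s)$ for $\xi\le c$ and for $\xi\ge Q-c$. Define $\Psi(y,s)$ and $y_*(s)$ by
$$
\Psi_y=\cW(\Psi,s),\quad\Psi(0,s)=0,\quad\Psi(y_*,s)=Q.
$$
The jet with flux $Q$ and speed $\cW$ is
$$
\psi=Qh_\eta(\Psi/Q),\quad V=0,\quad P=-W^2/2,\quad 0\le y\le y_* .
$$
Substitution in \eqref{G} gives
\begin{equation}\label{JET}
g=(\cW\cW_s)(\Psi,s)-WW'\quad\text{for}\quad\Psi\le Q(1-\eta).
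\end{equation}
In the remaining layer, whose length is $O(\eta)$, the residual is bounded. Indeed, for constant $\eta$ the terms containing $h_\eta''$ cancel. If $\eta$ varies, the additional terms are bounded because $|\eta'|\le C\eta$.

\medskip
\textbf{Walls.} For $\omega\ge1$ put
$$
k_\omega(t)=\theta\Big(\frac{t-1}\eta\Big)\theta\Big(\frac{\omega-t}\eta\Big),\quad K(\omega)=\int k_\omega^2\,t^{-1-2/m}\,dt .
$$
A wall with parameters $(y_*,\Gamma,\omega)$ is the swirl $V=\Gamma r^{-1}k_\omega(y/y_*)$, in a region where $\psi$ is constant. Away from its two edges it is a potential vortex.

\begin{lemma}\label{L1}
Let $\psi,V,P$ be given for $y\le y_*(s)$ and admit a smooth continuation by $\psi=\mathrm{const}$, $V=0$, $P=-W(s)^2/2$. Suppose that
\begin{gather*}
0<W\le C,\quad|W'|\le C,\quad y_*\asymp W^{-1},\quad|y_*'|\le CW^{-2},\\
M:=\int_0^{y_*}(\psi_y^2+P)\,dy\asymp W,\quad\Big|\int_0^{y_*}g\,dy\Big|\le C\eta .
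\end{gather*}
Then there is a wall $(y_*,\Gamma(s),\omega(s))$, with $1+c\le\omega\le C$, such that $P=0$ for $y\ge\omega y_*$ and
\begin{equation}\label{FF}
\int_0^\infty(\psi_y^2+P)\,dy=0 .
\end{equation}
Moreover, there is a smooth function $S_2$, supported in $1+3\eta\le y/y_*\le\omega-3\eta$, such that
$$
\int_{y_*}^\infty|g-\partial_yS_2|\,dy\le C\eta .
$$
\end{lemma}

\begin{proof}
Write $t=y/y_*$. For each $\omega$ exactly one $\Gamma>0$ makes $P$ vanish outside the wall. By \eqref{CYC} we then have
\begin{equation}\label{PW}
P=-\frac{W^2}{2K(\omega)}\int_t^\infty k_\omega^2(\tau)\tau^{-1-2/m}\,d\tau,\quad t\ge1 .
\end{equation}
So \eqref{FF} is equivalent to
$$
\frac1{K(\omega)}\int k_\omega^2\,t^{-2/m}\,dt=1+\Theta,\quad\Theta=\frac{2M}{W^2y_*}\asymp1 .
$$
For $\omega\ge1+4\eta$ the left-hand side is a smooth function of $(\omega,\eta)$ up to $\eta=0$, as one sees by rescaling the two transition intervals. At $\eta=0$ it is the mean of $t$ over $(1,\omega)$ with the weight $t^{-1-2/m}$. This mean has a positive derivative in $\omega$ and increases from $1$ to $\infty$. Hence $\omega$ is a smooth function of $(\Theta,\eta)$ with bounded derivatives.

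By \eqref{G}, $M'=\int_0^{y_*}g\,dy-\frac12W^2y_*'=O(1)$. Therefore $|\Theta'|+|\omega'|\le C/W$, and \eqref{PW} gives $|P_s|\le CW$ in the wall. There $g=P_s$, and \eqref{G}, \eqref{FF} show that
$$
\int_{y_*}^\infty P_s\,dy=-\int_0^{y_*}g\,dy=O(\eta).
$$
Let $\vartheta=\theta((t-1)/3\eta)\,\theta((\omega-t)/3\eta)$. The part of the wall where $\vartheta\ne1$ has length $O(\eta/W)$, so $\int_{y_*}^\infty(1-\vartheta)|P_s|\,dy\le C\eta$. Choose $d(s)$ so that $\int\vartheta(P_s-d)\,dy=0$. Then $|d|\int\vartheta\,dy\le C\eta$, and we may take $S_2=\int_0^y\vartheta(P_s-d)\,dy$.
\end{proof}

\textbf{Columns.} Take the jet with $Q=1$, $W=1$ and speed
$$
\cW^-(\xi)=(1+2\delta b(\xi))^{1/2}.
$$
Surround it by the wall of Lemma~\ref{L1}, and multiply $\psi$ by $1-\theta(y/D)$, where $D=C_0/\eta$ and $C_0$ is a large constant. The last operation creates a slow return flow. The resulting profile $(\psi^\delta,V^\delta,P^\delta)$ does not depend on $s$, and we call it the column with parameter $\delta$. In the jet, outside its edge layer, $B=\delta b(\psi)$. The edge layer contributes $O(\eta)$ to the energy flux, and the return flow contributes $O(\eta^2)$. Thus
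\begin{equation}\label{FLUX}
\int_{\R^m}Bv_z\,dx=|S^{m-1}|\,(\delta+O(\eta)).
\end{equation}

The next lemma joins a column to a thinner and faster one.

\begin{lemma}\label{L2}
There are a number $\hat\delta=2\lambda^{-2}\delta(1+O(\delta))$ and a profile on $0\le s\le6$ with the following properties.
\begin{enumerate}
\item[(a)] Near $s=0$ it is the column with parameter $\delta$. Near $s=6$ it equals
$$
\big(\tfrac12\psi^{\hat\delta}(2\lambda y),\ \lambda V^{\hat\delta}(2\lambda y),\ \lambda^2P^{\hat\delta}(2\lambda y)\big).
$$
\item[(b)] It is supported in $y\le C/\eta$, and $|\psi_y|+|V|+|P|\le C$. For each $s$,
$$
\int_{\R^m}\big(|\partial_r\psi_y|+|\partial_rV|+|V|/r\big)^p\,dx\le C\eta^{1-p}.
$$
\item[(c)] $g=g_0+\partial_yS_1+\partial_yS_2$, where $g_0=0$ for $y\le c$ and $\int|g_0|\,dy\le C\eta$ for each $s$.
\item[(d)] There are cut-off functions $0\le\alpha_i(y,s)\le1$, $i=1,2$, with disjoint compact supports in $\{y\ge c,\ 0<s<6\}$, such that $\alpha_i=1$ on the support of $S_i$. On the support of $\alpha_1$ we have $y\le C$, $V=0$ and $|S_1|+|\partial_r\psi_y|\le C\delta$. On the support of $\alpha_2$ the function $\psi$ is locally constant and $V=\Gamma(s)/r$.
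\end{enumerate}
The derivatives of $\psi,V,P,S_i,\alpha_i$ up to any fixed order are $O(\Lambda)$.
\end{lemma}

\begin{proof}
There are six steps, each occupying a unit interval of $s$. Within a step the parameters move between their end values by means of a fixed smooth function, constant near the ends of the interval. We postpone the return flow until the end. In Steps 1, 2, 3 and 6 the flow is surrounded by the wall of Lemma~\ref{L1}, called the outer wall, and this defines $S_2$. In Steps 4 and 5 we put $S_2=0$. The function $S_1$ is nonzero only in Step 1.

\emph{Step 1: exchange.} Put $\cW^+(\xi)=(1+2\lambda^2\hat\delta\,b(2\xi))^{1/2}$, and define $\hat\delta$ by
$$
\int_0^1\cW^+\,d\xi=\int_0^1\cW^-\,d\xi .
$$
The two sides equal $1+\lambda^2\hat\delta/2+O(\hat\delta^2)$ and $1+\delta+O(\delta^2)$, so $\hat\delta$ has the stated form. Take the jet with $Q=1$, $W=1$ and speed $\cW=(1-\tau)\cW^-+\tau\cW^+$, where $\tau(s)$ goes from $0$ to $1$. By \eqref{JET}, outside the edge layer
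$$
g=\partial_yS_1,\quad S_1=\int_0^{\Psi}\cW_s(\xi,s)\,d\xi .
$$
By the choice of $\hat\delta$, the function $S_1$ is supported in $c\le\Psi\le1-c$. Both $S_1$ and $\partial_r\Psi_y=r^{m-1}\cW\cW_\xi$ are $O(\delta)$. Lemma~\ref{L1} applies, since $M=\frac12W^2y_*(1+O(\delta))$.

\emph{Step 2: splitting.} Let $\psi^0$ be the stream function at the end of Step 1. By the \emph{inner jet} we mean the jet with $Q=1/2$, $W=1$ and speed $\cW^+$. It occupies an interval $[0,y_1]$. Let $\psi^1$ coincide with the inner jet on this interval, and let
$$
\psi^1=\tfrac12+\tfrac12\tilde h_\eta(2(y-y_1))\quad\text{for}\quad y\ge y_1 .
$$
Since $\cW^+=1$ for $\xi\ge1/2-c$, the difference $\psi^1-\psi^0$ is supported in two intervals of length $O(\eta)$, near $y_1$ and $y_*=y_1+1/2$. It is $O(\eta)$, and its first and second derivatives are $O(1)$ and $O(1/\eta)$. Take $\psi=(1-\tau)\psi^0+\tau\psi^1$ and $P=-1/2$. For $y\le y_*$ the residual is bounded and is supported in these two intervals. Lemma~\ref{L1} applies as before.

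\emph{Step 3: peeling.} Let $(y_1,\Gamma^*,\omega^*)$ be the wall that Lemma~\ref{L1} assigns to the inner jet alone, and let $P^*$ be the corresponding pressure. Keep the inner jet fixed. Surround it by the \emph{inner wall} $(y_1,\Gamma^*,\omega)$, where
$$
\omega=\omega^*-\rho^2,\quad\rho\ \text{decreases from}\ \sqrt{\omega^*-1}\ \text{to}\ \eta .
$$
At the outer end $y_2=\omega y_1$ of the inner wall the pressure equals $-W^2/2$, where
$$
W^2=1-K(\omega)/K(\omega^*).
$$
We have $0\le K'\le C$, and $K'\ge c$ for $1+4\eta\le\omega\le\omega^*$. Hence $W\asymp\rho$ and $|dW/d\rho|\le C$. Also $W$ is a smooth function of $\rho$ up to $\rho=0$. Outside the inner wall place the \emph{shell}
$$
\psi=\tfrac12+\tfrac12\tilde h_\eta\big(2W(y-y_2)\big),\quad P=-\tfrac12W^2,\quad y_2\le y\le y_*:=y_2+\frac1{2W}.
$$
For $\omega=1$ this is the final state of Step 2.

In the inner jet $g=0$. In the inner wall $g=P_s$ is bounded, and it vanishes for $y/y_1\le\omega-2\eta$. In the shell $g=((\tilde h_\eta')^2-1)WW'$, which is supported in a set of length $O(\eta/W)$. Altogether $\int_0^{y_*}|g|\,dy\le C\eta$.

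To apply Lemma~\ref{L1} it remains to check that $M\asymp W$. On $[0,y_2]$ the pressures $P$ and $P^*$ differ by $O(\eta)$, and only on a set of length $O(\eta)$. By \eqref{FF} for the inner jet,
$$
\int_0^{y_2}(\psi_y^2+P)\,dy=\int_{y_2}^{\omega^*y_1}|P^*|\,dy+O(\eta^2).
$$
The integral on the right lies between $0$ and $CW^2$. The shell contributes $\frac14W(1+O(\eta))$ to $M$. Since $W\ge c\eta$, we obtain $M\asymp W$.

\emph{Step 4: removal of the outer wall.} Now $W\asymp\eta$. Freeze $\psi$ and the two edges of the outer wall. Let $\rho$ decrease from $\eta$ to $0$, and keep the strength $\Gamma$ of the outer wall proportional to $W(\rho)$. The pressure in the inner jet then remains equal to $-1/2$. The edge of the inner wall moves by $O(\eta^2)$, so its swirl does not reach the shell. The residual is $P_s=O(\eta^2)$, on a set of length $O(1/\eta)$.

\emph{Step 5: removal of the shell.} In the shell replace $\psi-\frac12$ by $(1-\tau)(\psi-\frac12)$. No swirl is left in the shell or beyond it. By \eqref{G} and the bound $\int|\tilde h_\eta''|\le C$, we have $\int|g|\,dy\le C\eta$. At the end only the inner jet and its wall $(y_1,\Gamma^*,\omega^*)$ remain.

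\emph{Step 6: contraction.} Take the jet with $Q=1/2$ and speed
$$
\cW=\big(W^2+2\lambda^2\hat\delta\,b(2\xi)\big)^{1/2},
$$
where $W(s)$ goes from $1$ to $\lambda$. At the same time let $\eta$ go to $\hat\eta=\hat\delta^{2p}$. The right-hand side of \eqref{JET} vanishes, and Lemma~\ref{L1} applies as in Step 1. At the end $\cW=\lambda(1+2\hat\delta b(2\xi))^{1/2}$.

\emph{Conclusion.} Everything constructed so far lies in $y\le C/\eta$. Multiply $\psi$ by $1-\theta(y/D)$, where $D=C_0/\eta$ in Steps 1--5 and $D$ moves to $C_0/(2\lambda\hat\eta)$ in Step 6. For large $C_0$ this changes only the region beyond all the walls. It adds a residual $O(\eta^2)$ on a set of length $O(1/\eta)$. This proves (a) and (c).

In (d), take for $\alpha_1$ a cut-off to the interior of the jet of Step 1. Take for $\alpha_2$ a cut-off to the part of the outer wall where $k_\omega=1$.

To prove (b), note that each jet, wall, shell or return flow lies in a region $y\le C/W$ for some $c\eta\le W\le C$, and its velocity is $O(W)$. The $y$-derivative of this velocity is $O(W^2/\eta)$ in layers of total length $O(\eta/W)$, and $O(W^2)$ elsewhere. In a wall we also have $y\asymp1/W$. So each piece contributes at most $CW^{p-1+p/m}\eta^{1-p}\le C\eta^{1-p}$ to the integral in (b).

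Finally, all the functions are obtained from fixed smooth ones by rescalings by powers of $\eta$, by the equation for $\Psi$, by integration, and by algebraic operations and implicit functions whose denominators are bounded below by powers of $\eta$. This gives the bounds on the derivatives.
\end{proof}

\section{Oscillating corrections. The proof of the main result}

We first remove the terms $S_1$ and $S_2$. Work in the slab $0<z<6/\kappa$, and take the Lebesgue norms $\|\cdot\|_p$ over this slab with respect to the measure $dx\,ds$. The operators $\nabla$ and $\mathrm{div}$ still refer to the variables $(x,z)$. Let $\|G\|_*$ be the least constant such that
$$
\Big|\iint G\cdot\varphi\,dx\,ds\Big|\le\|G\|_*\|\nabla\varphi\|_p\quad\text{for all}\quad\varphi\in C_0^\infty(\R^n).
$$

\begin{lemma}\label{L3}
There is $N=N(n,p)$ with the following property. If $\delta$ is small and $\kappa\le\eta^N$, then there are a smooth solenoidal field $u$ and a smooth function $q$ in the slab, which coincide near its ends with the columns of Lemma~\ref{L2}(a). They are supported in $y\le C/\eta$ and satisfy
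$$
|u|+|q|\le C,\quad\|\nabla u\|_p\le C\eta^{-1/p'},\quad\|\dv(u\otimes u)+\nabla q\|_*\le C\kappa\eta .
$$
\end{lemma}

\begin{proof}
If $F$ has compact support in the slab, then $\|\dv F\|_*\le\|F\|_{p'}$. Since $p<m$, Hardy's inequality in the variable $x$ gives $\|G\|_*\le C\|rG\|_{p'}$. All fields below are supported in $r\le\Lambda$. Call a field \emph{negligible} if its norm $\|\cdot\|_*$ is at most $\Lambda\kappa^{5/4}$. For large $N$ this is less than $\kappa\eta$.

We need an estimate for oscillating fields. Let $a$ be a vector field with compact support in the slab, bounded by $\Lambda M$ together with its derivatives up to order two. On its support let $|\nabla\phi|\ge1/\Lambda$, and let the derivatives of $\phi$ of orders one to three be $O(\Lambda)$. With $\nu=\nabla\phi/|\nabla\phi|^2$ we have
$$
ae^{i\phi/\ell}=\dv(-i\ell e^{i\phi/\ell}a\otimes\nu)+i\ell e^{i\phi/\ell}\,\dv(a\otimes\nu).
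$$
Applying this identity twice, we get for $\ell\le1$
\begin{equation}\label{OSC}
\|ae^{i\phi/\ell}\|_*\le\ell\,\|a\otimes\nu\|_{p'}+\Lambda M\ell^2\le\Lambda M\ell .
\end{equation}

\emph{The profile.} Let $v$ be the field \eqref{VEL} corresponding to the profile of Lemma~\ref{L2}. By part (b) of that lemma, $\|\nabla v\|_p\le C\eta^{-1/p'}$. Put $S_0=\int_0^yg_0\,dy$. Then $g_0=\mathrm{div}_x(r^{1-m}S_0e_r)$, $|S_0|\le C\eta$, and $S_0=0$ for $y\le c$. Since $(m-1)p'>m$, we obtain $\|g_0e_z\|_*\le C\eta$. By \eqref{RES},
\begin{equation}\label{BASE}
\big\|\dv(v\otimes v)+\nabla P-\kappa\,\partial_y(S_1+S_2)e_z\big\|_*\le C\kappa\eta .
\end{equation}

\emph{Mean stresses.} Consider a tensor
$$
T=T_{rr}\,e_r\otimes e_r+T_{rz}(e_r\otimes e_z+e_z\otimes e_r)+T_{zz}\,e_z\otimes e_z,\quad T_{rz}=-\kappa r^{1-m}S_i .
$$
Suppose that its coefficients are functions of $(r,s)$, vanish outside the support of $\alpha_i$, and are $O(\Lambda\kappa)$ together with their derivatives. Put
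$$
P_T=\int_r^\infty\varrho^{1-m}\partial_\varrho(\varrho^{m-1}T_{rr})\,d\varrho .
$$
Since $\partial_z=\kappa\partial_s$,
\begin{equation}\label{MEAN}
\dv T+\nabla P_T=-\kappa\,\partial_yS_i\,e_z+O(\Lambda\kappa^2).
\end{equation}
We now construct solenoidal fields $w_i$, vanishing outside the supports of $\alpha_i$, whose mean momentum fluxes are of this form.

\emph{The wave in the jet.} Let $\phi=\arccos(x_1/r)$ be the polar angle in $\R^m$. Then $|\nabla\phi|=1/r$ and $\nabla\phi\perp e_r,e_z$. Let $0\le\zeta(\phi)\le1$ vanish within distance $\eta^{p'}$ of the two poles and equal $1$ at distances greater than $2\eta^{p'}$ from them. Put
$$
\sigma=(\kappa\delta)^{1/2},\quad\ell=\sigma\eta^{1/p'},\quad a_0=\alpha_1e_r-2\delta^{-1}r^{1-m}S_1e_z,\quad a=\zeta a_0 ,
$$
so that $|a|\le C$. Define
$$
w_1=\sigma\,\dv\big(\ell\sin(\phi/\ell)(a\otimes\nu-\nu\otimes a)\big)=\sigma\big(a\cos(\phi/\ell)+\ell\,\tilde a\sin(\phi/\ell)\big),
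$$
where $\tilde a=\dv(a\otimes\nu-\nu\otimes a)$. This field is solenoidal, being the divergence of a skew-symmetric matrix. Also $|\nabla w_1|\le C\sigma/\ell+\Lambda\sigma\le C\eta^{-1/p'}$, and $r\asymp1$ on the support of $w_1$.

On this support $v=\psi_ye_z+\kappa\hat ve_r$, so $v\cdot\nabla\phi=0$. Consequently
$$
v\cdot\nabla w_1+w_1\cdot\nabla v=(w_1\cdot e_r)\,\partial_r\psi_y\,e_z+O(\Lambda\kappa\sigma).
$$
By \eqref{OSC} and the bound $|\partial_r\psi_y|\le C\delta$, the norm of this field is at most $C\sigma\ell\delta$ plus a negligible amount. By the choice of parameters,
$$
\sigma\ell\delta=\kappa\delta^2\eta^{1/p'}=\kappa\eta .
$$
Next, with $T=\frac12\sigma^2a_0\otimes a_0$,
$$
w_1\otimes w_1=T-(1-\zeta^2)T+\tfrac12\sigma^2a\otimes a\cos(2\phi/\ell)+O(\Lambda\kappa\ell).
$$
The tensor $T$ is of the form considered in \eqref{MEAN}, with $i=1$. The second term is $O(\kappa)$ on a set of measure $O(\eta^{p'})$, so its $L^{p'}$ norm is $O(\kappa\eta)$. Since $a\cdot\nabla\phi=0$, the divergence of the third term is $\frac12\sigma^2\dv(a\otimes a)\cos(2\phi/\ell)$, which is negligible by \eqref{OSC}. The divergence of the last term is negligible as well. With $q_1=P_T$ we obtain, for $i=1$,
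\begin{equation}\label{WAVE}
\big\|\dv(v\otimes w_i+w_i\otimes v+w_i\otimes w_i)+\nabla q_i+\kappa\,\partial_yS_i\,e_z\big\|_*\le C\kappa\eta .
\end{equation}

\emph{The wave in the wall.} Now put $\ell=\kappa^{1/4}$, $X=r/\ell$, $Z=z/\ell$, $\beta=-2r^{1-m}S_2$, and
\begin{gather*}
\Xi=\alpha_2\cos X\cos Z+\beta\sin X\sin Z,\quad\Phi=\kappa^{1/2}\ell\,r^{m-1}\Xi,\\
w_2=r^{1-m}(\partial_r\Phi\,e_z-\partial_z\Phi\,e_r)=\kappa^{1/2}\big(w^0+O(\Lambda\ell)\big),\quad w^0=\Xi_Xe_z-\Xi_Ze_r .
\end{gather*}
The field $w_2$ is solenoidal, and $|\nabla w_2|\le\Lambda\kappa^{1/4}$. On its support $v=\Gamma(s)r^{-2}ix$. The terms without $\Gamma'$ cancel in the linear part, which equals
$$
v\cdot\nabla w_2+w_2\cdot\nabla v=\kappa\Gamma'r^{-1}(w_2\cdot e_z)\,e_\theta=O(\Lambda\kappa^{3/2}).
$$

Denote the mean over $(X,Z)$ by a bar. Since $\Xi_{XX}+\Xi_{ZZ}=-2\Xi$, the field $w^0$ solves the stationary Euler equations in the variables $(X,Z)$. Its pressure $q^0$ is $-\frac12|w^0|^2-\Xi^2$ minus the mean of this expression. Hence the terms of order $1/\ell$ in $\dv(w^0\otimes w^0+q^0I)$ cancel. What remains is $\dv\overline{w^0\otimes w^0}$ plus a trigonometric polynomial in $(X,Z)$ with zero mean and coefficients $O(\Lambda)$. After multiplication by $\kappa$ this polynomial is negligible, by \eqref{OSC}.

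Finally, $-\overline{\Xi_X\Xi_Z}=\alpha_2\beta/2=-r^{1-m}S_2$. So $T=\kappa\,\overline{w^0\otimes w^0}$ is of the form considered in \eqref{MEAN}, with $i=2$. This proves \eqref{WAVE} for $i=2$, with $q_2=P_T+\kappa q^0$.

The supports of $w_1$ and $w_2$ are disjoint. By \eqref{BASE} and \eqref{WAVE}, the pair $u=v+w_1+w_2$, $q=P+q_1+q_2$ has all the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Suppose first that $n$ is odd and \eqref{RANGE} holds.

\emph{Choice of scales.} Let $\mu>0$ be small and $\lambda^2=2^{1+\mu}$. Start from a sufficiently small $\delta_0$, and put $\delta_{j+1}=\hat\delta_j$ and $\eta_j=\delta_j^{2p}$. Since $\delta_{j+1}=2^{-\mu}\delta_j(1+O(\delta_j))$, the limit
$$
E=\lim_{j\to\infty}2^{\mu j}\delta_j
$$
exists and is positive. Define
$$
U_j=\lambda^j,\quad R_j=(2\lambda)^{-j/m},\quad\kappa_j=U_j^{p-3}R_j^{1-p}\eta_j^{1-p}\delta_j^{-2},\quad L_j=R_j/\kappa_j .
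$$
Then $U_j^3R_j^m=2^{\mu j}$. As $j\to\infty$,
$$
\frac{\log_2\kappa_j}j\to\frac{p(n+2)-3n}{2m}+O(\mu),\qquad\frac{\log_2L_j}j\to\frac{3(n-1)-p(n+2)}{2m}+O(\mu).
$$
By \eqref{RANGE} both limits are negative for small $\mu$, while $\eta_j\asymp2^{-2p\mu j}$. Fix $\mu$ so small that $\kappa_j$, $L_j$, $R_j$ and $U_j^2R_j^m$ decay geometrically even after multiplication by any of the finitely many powers of $1/\eta_j$ that occur in the proof. Choose $j_0$ so that $\kappa_j\le\eta_j^N$ for all $j\ge j_0$.

\emph{Gluing.} Put $z_{j_0}=0$ and $z_{j+1}=z_j+6L_j$. These numbers have a finite limit $z_\infty$. Let $u_j,q_j$ be given by Lemma~\ref{L3} with parameters $\delta_j,\kappa_j$. In the slab $\Sigma_j=\{z_j<z<z_{j+1}\}$ define
$$
u=U_j\,u_j\Big(\frac x{R_j},\frac{z-z_j}{R_j}\Big),\quad q=U_j^2\,q_j\Big(\frac x{R_j},\frac{z-z_j}{R_j}\Big).
$$
By Lemma~\ref{L2}(a), neighbouring pieces join smoothly. For $z\le0$, continue the first column and multiply its $\psi,V,P$ by a smooth function of $z$ which equals $1$ near $0$ and vanishes for $z\le-1$. Define the velocity there by \eqref{VEL}. For $z\ge z_\infty$ put $u=0$, $q=0$. Then $u$ and $q$ have compact support and are smooth outside the point $(0,z_\infty)$.

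Let $G=\dv(u\otimes u)+\nabla q$ outside this point, and put $e_j=2^{\mu j}\delta_j^2$. This sequence is summable. Rescaling the estimates of Lemma~\ref{L3} and using the definition of $\kappa_j$, we find
\begin{gather}
\|\nabla u\|_{L^p(\Sigma_j)}\le CU_jR_j^{n/p-1}\kappa_j^{-1/p}\eta_j^{-1/p'}=Ce_j^{1/p},\label{E1}\\
\Big|\int_{\Sigma_j}G\cdot\varphi\Big|\le CU_j^2R_j^{n/p'}\kappa_j^{1/p}\eta_j\,\|\nabla\varphi\|_{L^p(\Sigma_j)}=Ce_j^{1/p'}\|\nabla\varphi\|_{L^p(\Sigma_j)}.\label{E2}
\end{gather}
For the last equality, note that the product of the two coefficients is $U_j^3R_j^m\eta_j^{1/p}=e_j$.

On every cross-section of $\overline{\Sigma_j}$, the integral of $|u|+|u|^2+|q|$ is at most $CU_j^2R_j^m/\eta_j$. This bound tends to zero. In particular $u\in L^2$ and $q\in L^1$. Moreover, if we integrate by parts in $\{z<z_j\}$ against a test function, the boundary terms vanish as $j\to\infty$. Together with \eqref{E1}, this shows that $u\in W^{1,p}(\R^n)$ and $\dv u=0$. It also shows that the distribution $\dv(u\otimes u)+\nabla q$ is the functional
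$$
\mathcal G(\varphi)=\lim_{j\to\infty}\int_{\{z<z_j\}}G\cdot\varphi .
$$
By \eqref{E2} and H\"older's inequality for series, the limit exists and defines a bounded functional on $W^{1,p}(\R^n)$. For solenoidal test fields, $\mathcal G(\varphi)=[u,\varphi]$. Mollifications of $u$ are such fields, so $[u,u]=\mathcal G(u)$.

\emph{The energy flux.} By \eqref{BER} and \eqref{FLUX},
$$
\int_{\{z<z_j\}}G\cdot u=\int_{\{z=z_j\}}Bu_z\,dx=|S^{m-1}|\,2^{\mu j}\big(\delta_j+O(\eta_j)\big).
$$
Therefore
$$
[u,u]=|S^{m-1}|\,E>0 .
$$
A dilation and a translation put the support of $u$ inside $\Omega$. This settles the case under consideration.

\emph{The remaining cases.} Let $n$ and $p$ be as in the theorem. Let $n'\ge3$ be the least odd number such that $p<3n'/(n'+2)$. Then $n'\le n$, and \eqref{RANGE} holds with $n'$ in place of $n$. For $n'=3$ this is the assumption $p>6/5$. For $n'\ge5$ it follows from
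$$
p\ge\frac{3(n'-2)}{n'}>\frac{3(n'-1)}{n'+2}.
$$
Let $u,q$ be the pair constructed above in $\R^{n'}$, and suppose that $n'<n$. Take a nonzero $\chi\ge0$ in $C_0^\infty(\R^{n-n'})$, and put
$$
\tilde u=\chi\,(u,0),\quad\tilde q=\chi^2q .
$$
Then $\dv\tilde u=0$ and
$$
\dv(\tilde u\otimes\tilde u)+\nabla\tilde q=\big(\chi^2\mathcal G,\ q\nabla\chi^2\big).
$$
The bounds of Lemma~\ref{L3} give $\|rq\|_{L^{p'}(\Sigma_j)}\le C\eta_j^{-C}L_je_j^{1/p'}$, so $rq\in L^{p'}(\R^{n'})$. By Hardy's inequality, $q\nabla\chi^2$ is a bounded functional on $W^{1,p}(\R^n)$. It acts only on the last $n-n'$ components, and these vanish for $\tilde u$. Hence
$$
[\tilde u,\tilde u]=[u,u]\int\chi^3\ne0 .
$$
After a dilation and a translation, $\tilde u\in D_p$. Theorem~\ref{T2}, and with it Theorem~\ref{T1}, is proved.
\end{proof}

\section{Corollaries}

For power-law fluids we obtain the exact threshold in odd dimensions. For $n=3$ it is $p=9/5$, and the counterexamples cover the whole interval $6/5<p<9/5$.

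\begin{corollary}
Let $n\ge3$ be odd and $p>2n/(n+2)$. The energy identity holds for all solutions of \eqref{PL}, with all $f\in W^{-1,p'}(\Omega)$, if and only if $p\ge3n/(n+2)$. If $p<3n/(n+2)$, then there are arbitrarily small $f$ for which \eqref{PL} has at least two solutions.
\end{corollary}

\begin{proof}
Sufficiency was noted in Section 2. If $p<3n/(n+2)$, take $u$ from Theorem~\ref{T2}. The field $tu$ solves \eqref{PL} with a right-hand side of norm $O(|t|^{p-1}+t^2)$. Choose a small $t$ with $[tu,tu]<0$. Then $tu$ violates the energy inequality, so it differs from the approximation solution of \cite{FMS,DMS}.
\end{proof}

We end with the linear problem. For the scalar equation, and hence for the vector equation without pressure, a solenoidal drift in $L^2(\Omega)$ guarantees uniqueness. In the presence of pressure even a drift in $W_0^{1,2}(\Omega)$ does not.

\begin{corollary}
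For $n\ge5$ there is a compactly supported solenoidal field $a\in W_0^{1,2}(\Omega)$ such that the homogeneous Oseen problem
$$
-\Delta v+\dv(v\otimes a)+\nabla q=0,\quad v\in V_2,
$$
has a nontrivial solution.
\end{corollary}

\begin{proof}
Let $u$ and $f$ be as in the first part of Theorem~\ref{T1}, and put $a=u$. Then $u$ solves the Oseen problem with drift $a$ and right-hand side $f$. Replace $a$ by its mollifications and solve the resulting problems by the Lax--Milgram lemma. The mollifications converge to $a$ in $L^2(\Omega)$. So a weak limit $u_1$ of these solutions solves the same problem as $u$, and it satisfies $\int_\Omega|\nabla u_1|^2\,dx\le(f,u_1)$. Since $u$ violates this inequality, $v=u-u_1\ne0$.
\end{proof}

\end{document}
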